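\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
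\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HHH}{HHH}
\DeclareMathOperator{\cab}{cab}

\title[Cherednik algebras as equivariant traces]{Rational Cherednik algebras as equivariant traces of Hecke categories, and colored torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct rational Cherednik algebras from Soergel bimodules, and use this to make them act on an equivariant form of link homology. First, for every finite Coxeter group we define an action of a two-dimensional torus on the trace of the Hecke category. We prove that the universal rational Cherednik algebra is an equivariant Ext algebra there, its two parameters being the equivariant parameters. Second, we show that a braid which is a rational power $c$ of the full twist is fixed by a circle in this torus. Its equivariant annular homology gives a module in category $\cO_c$. For powers of a Coxeter braid prime to the Coxeter number, this is the irreducible finite dimensional module, also in noncrystallographic types. Third, we prove that the triply graded homology of a positive torus knot, colored by any Young diagram, is the associated graded of the hook part of an irreducible module with minimal support. This categorifies a theorem of Etingof, Gorsky and Losev.
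\end{abstract}

\maketitle

\section{Introduction}

This paper explains why rational Cherednik algebras govern the invariants of torus knots. Gorsky, Oblomkov, Rasmussen and Shende \cite{GORS} found the HOMFLY polynomial of a torus knot in the character of a finite dimensional Cherednik module, and conjectured a lift to Khovanov--Rozansky homology. Etingof, Gorsky and Losev \cite{EGL} found all the colored polynomials in the characters of modules with minimal support. These identities were proved by computing the two sides separately.

Our explanation is the following. A closed braid lies in a solid torus, and the solid torus can be rotated in two directions. We show that these rotations act on the category in which annular link homology takes values, and that working equivariantly produces the Cherednik algebra. A torus knot is an orbit of a circle of rotations, so it gives a module. The slope of the circle is the parameter $c$.

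\subsection{}
Let $W\ne 1$ be a finite Coxeter group and $\h$ its complexified reflection representation, to which we allow adding a trivial summand. Let $S$ be the set of reflections, $N=|S|$, and $R=\CC[\h]$. For $s\in S$ let $\alpha_s\in\h^*$ and $\alpha_s^\vee\in\h$ be the root and the coroot. The universal rational Cherednik algebra $\mathbf H$ (with equal parameters, see \cite{EG}) is the quotient of $\CC W\ltimes T(\h\oplus\h^*)[\hbar,\bc]$ by the relations
\begin{equation}\label{rel}
[x,x']=[y,y']=0,\qquad [y,x]=\hbar\,(x,y)-\bc\sum_{s\in S}(\alpha_s,y)(x,\alpha_s^\vee)s,
\end{equation}
where $x,x'\in\h^*$ and $y,y'\in\h$. It is bigraded by (weight, degree): $W$ has bidegree $(0,0)$, $\h^*$ has $(1,0)$, $\h$ has $(-1,2)$, and $\hbar,\bc$ have $(0,2)$. Setting $\hbar=\bc=0$ gives $A=\CC W\ltimes S(\h\oplus\h^*)$. Setting $\hbar=1$, $\bc=c$ gives $H_c$. We write $\cO_c$ for its category $\cO$ and $L_c(\tau)$ for the irreducible module with lowest weight $\tau$.

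Let $\cH$ be the Hecke category, the monoidal category of complexes of Soergel bimodules for $W$. Let $\tr:\cH\to\cT$ be the functor to its categorical trace, and let $E=\End(\tr\one)$. This dg algebra has cohomology in nonpositive degrees, and $E_0:=H^0(E)=\CC W\ltimes R$, see \cite{GHW}. It follows that $\Ext_E(E_0,E_0)=A$. Let $\Br$ be the braid group of $W$ and $\pi\in\Br$ the full twist. Here is the first of our three theorems.

\begin{theorem}\label{main1}
The torus $\TT=S^1\times S^1$ acts on $\cT$. The first factor is the rotation of the trace, and the second comes from the central element $\pi$. The object $\tr\one$ has a unique equivariant structure, and there is an isomorphism of bigraded algebras
$$
\Ext_{E,\TT}(E_0,E_0)\cong\mathbf H
$$
which takes the two equivariant parameters to $\hbar$ and $\bc$.
\end{theorem}

\subsection{}
A braid $\beta$ has a Rouquier complex $F_\beta\in\cH$. Its \emph{annular homology} is the bigraded $A$-module
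$$
\AH(\beta)=H^*\big(\Hom(\tr\one,\tr F_\beta)\otimes_E E_0\big).
$$
For $W=S_n$, the hook components of $\AH(\beta)$ form the triply graded Khovanov--Rozansky homology $\HHH(\beta)$ of the closure of $\beta$.

Let $c=m_0/n_0$ in lowest terms, with $n_0>0$. The braid $\beta$ is \emph{periodic of slope $c$} if $\beta^{n_0}=\pi^{m_0}$. Let $\TT_c=\{(u^{n_0},u^{m_0})\}\subset\TT$. For an irreducible representation $\tau$ of $W$, let $\chi_\tau$ be its character and $\kappa(\tau)$ the scalar by which $\sum_{s\in S}s$ acts on it.

\begin{theorem}\label{main2}
Let $\beta$ be periodic of slope $c$, with image $w\in W$.

(i) The object $\tr F_\beta$ is $\TT_c$-equivariant. Its equivariant annular homology, specialized at $\hbar=1$, is a $\ZZ/2$-graded object $\Omega(\beta)$ of $\cO_c$, on which the centralizer of $\beta$ in $\Br$ acts. It is graded by weight and has a finite filtration by degree. There is a spectral sequence of $A$-modules from $\AH(\beta)$ to $\gr\Omega(\beta)$, whose differentials have weight zero and odd degree.

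(ii) The module $\Omega(\beta)$ is nonzero and is supported on $W\cdot\h^w$. Its graded superdimension is
$$
(1-q)^{-\dim\h}\sum_\tau\dim\tau\cdot\chi_\tau(w)\,q^{c(N-\kappa(\tau))}.
$$

(iii) Let $\h$ be irreducible of dimension $r$, let $h$ be the Coxeter number, and let $m>0$ be prime to $h$. Then $\Omega((\sigma_1\cdots\sigma_r)^m)\cong L_{m/h}(\CC)$.
\end{theorem}

The theorem requires neither that $W$ be crystallographic nor that $\h^w=0$.

\subsection{}
Now let $W=S_n$ and $\h=\CC^n$, with $n=dn_0$, $m=dm_0>0$ and $c=m_0/n_0$. The closure of the periodic braid $\beta=(\sigma_1\cdots\sigma_{n-1})^m$ consists of $d$ parallel copies of the torus knot $T(m_0,n_0)$, all lying on the torus. The group $S_d$ acts on $\HHH(\beta)$ by permuting the copies (Subsection \ref{cabling}). For a partition $\lambda$ of $d$, let $\HHH_\lambda(T(m_0,n_0))$ be the image of the corresponding primitive idempotent. This is the coloring by Schur functors of Gorsky and Wedrich \cite{GW}, in the framing given by the torus.

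\begin{theorem}\label{main3}
For every partition $\lambda$ of $d$, the minimally supported module $L_c(n_0\lambda)$ is a direct summand of $\Omega(\beta)$. It inherits a finite increasing filtration $F$ by graded $\CC S_n\ltimes R$-submodules, with $\h F_j\subset F_{j+1}$. The part of $\HHH_\lambda(T(m_0,n_0))$ in Hochschild degree $k$ and homological degree $2j$ is isomorphic to
$$
\Hom_{S_n}\big(\wedge^k\CC^n,\ \gr^F_jL_c(n_0\lambda)\big).
$$
The remaining gradings agree up to a shift which does not depend on $\lambda$ or $j$. The parts in odd homological degree vanish.
\end{theorem}

On Euler characteristics this is the formula for colored HOMFLY polynomials in \cite[Corollary 1.5]{EGL}. The proof uses the character formula of \cite{EGL} and the parity theorem of Hogancamp and Mellit \cite{HM}.

\subsection{}
Let us compare these results with earlier work. For $d=1$, an isomorphism of vector spaces as in Theorem \ref{main3} is the conjecture of \cite{GORS}. Ma \cite{Ma} proved it by computing the character of a Hodge filtration. For torus links, Boixeda Alvarez, Hameister and Ma \cite{BHM} relate Cherednik modules to affine Springer fibers and Hilbert schemes, and Kim and Oh \cite{KO} prove a shuffle theorem for the link homology. For Weyl groups, Cherednik algebras act on the $K$-theory and cohomology of affine Springer fibers \cite{VV,OY}. To our knowledge, an action coming from the complexes that define link homology has not been constructed before, even for $S_n$.

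Trinh \cite{T} defined a geometric version of $\AH$ for Weyl groups, and showed that on periodic braids its Euler characteristic is a virtual Cherednik character. He conjectured that $H_c$ acts on a modification of it. Theorem \ref{main2} gives such an action on the algebraic version. Ho and Li \cite{HL} identify $\cT$ with a category of character sheaves, but we do not use this, and we do not compare the two versions.

The cohomology of $E$ and the rotation of the trace were studied by Gorsky, Hogancamp and Wedrich \cite{GHW}. The principle that loop rotation produces differential operators, which is the case $c=0$ of Theorem \ref{main1}, is developed by Ben-Zvi and Nadler \cite{BN}. Coherent centrality of the full twist is due to Elias and Hogancamp \cite{EH}; we reprove it in the form we need. The circle action preserving a torus knot is also the starting point of refined Chern--Simons theory \cite{AS}.

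We do not prove that the spectral sequence of Theorem \ref{main2} always degenerates. We show this only for the hook components of positive torus links, which is what Theorem \ref{main3} needs. We also do not identify the filtration of Theorem \ref{main3} with a Hodge filtration.

\subsection{}
Section 2 fixes notation and recalls known facts.

Section 3 constructs the torus action and the equivariant objects.

Section 4 establishes the basic properties of annular homology.

Section 5 computes the equivariant Ext algebra and proves Theorem \ref{main1}.

Section 6 treats periodic braids and proves Theorem \ref{main2}.

Section 7 treats colored torus knots and proves Theorem \ref{main3}.

\section{Preliminaries and notation}

\subsection{Gradings and categories}
All vector spaces carry a $\ZZ$-grading called weight, and the word degree refers to cohomological degree. The shift $\la1\ra$ raises weights by one and is recorded by $q$. Let $\cV$ be the derived $\infty$-category of graded vector spaces. We work with presentable $\cV$-linear $\infty$-categories and colimit preserving functors \cite{Lu}. Tensor products are derived, and $\Hom(X,Y)$ is an object of $\cV$. The $i$-th homotopy group of the space of morphisms $X\to Y$ is the weight zero part of $H^{-i}\Hom(X,Y)$.

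For a space $Y$, let $\cV[Y]$ be the free $\cV$-linear category on $Y$. This construction is symmetric monoidal and preserves colimits.

\subsection{Soergel bimodules}\label{soergel}
Let $I\subset S$ be the simple reflections, and let $\sigma_s$ for $s\in I$ be the generators of $\Br$. Put $B_s=R\otimes_{R^s}R$. Let $\cS$ be the category of Soergel bimodules. It is generated by the $B_s$ under tensor products, sums, summands and weight shifts. Let $\cH$ be the category of dg modules over $\cS$; its compact objects are the bounded complexes in $\cS$. Functors out of $\cH$, and transformations between them, are determined by their restrictions to $\cS$.

For $J\subset I$ we define $\cS_J$ and $\cH_J$ in the same way from the $B_s$ with $s\in J$, keeping $\h$. Thus $\cH_\varnothing$ is the category of $R$-modules. Let $\rho$ be the monoidal functor from $\cH$ to the derived category of $R$-bimodules.

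We normalize the Rouquier complexes as
$$
F_s=[B_s\to R],\qquad F_s^{-1}=[R\to B_s\la-1\ra],
$$
with $R$ in degree zero. They satisfy the braid relations \cite{R1}, so each $b\in\Br$ gives an invertible object $F_b$. If $b$ has image $w\in W$ and exponent sum $e$, then $\rho(F_b)\cong R_w\la e\ra[e]$, where $R_w$ is $R$ with one action twisted by $w$. We fix these isomorphisms.

Since $F_b$ is invertible, $\End(F_b)=R$. So the space of automorphisms of $F_b$ is the discrete group $\CC^\times$, and $\rho$ is injective on it. Hence there are unique isomorphisms $F_bF_{b'}\cong F_{bb'}$ lifting the standard ones under $\rho$. They define Rouquier's monoidal functor $\Br\to\cH$. A direct computation gives
\begin{equation}\label{hom1F}
\Hom(\one,F_s)=R/(\alpha_s),\quad\text{in degree }0.
\end{equation}

Let $\Delta_w$ be the complex of the positive reduced lift of $w$, and let $\nabla_w$ be a shift of $\Delta_{w^{-1}}^{-1}$. By \cite{LW}, the shifts can be chosen so that $\Hom(\Delta_v,\nabla_w)$ is $R$ for $v=w$ and zero otherwise. Regard $\cH$ as an $R$-linear category through the right action. Then $(\Delta_w)$ and $(\nabla_w)$ are dual full exceptional collections over $R$.

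The Grothendieck ring of compact objects is the Hecke algebra, with relation $(F_s-1)(F_s+q)=0$. We write $\chi^q_\tau$ for its character which specializes to $\chi_\tau$ at $q=1$, $F_s=s$.

\subsection{Traces}
The trace $\Tr(\mathcal A)$ of a monoidal category $\mathcal A$ is the realization of its cyclic bar construction. This is a symmetric monoidal functor from monoidal categories to categories with an action of the circle, which we call rotation. For a group $\Gamma$ we have $\Tr(\cV[\Gamma])=\cV[LB\Gamma]$, where $L$ denotes the free loop space. The space $LB\Gamma$ is the groupoid of elements of $\Gamma$ modulo conjugation.

Put $\cT=\Tr(\cH)$. Since $\cH$ is rigid, \cite{GKRV,GHW} give
\begin{equation}\label{homtr}
\Hom_\cT(\tr\one,\tr X)=\HH(\cH;X\otimes-),
\end{equation}
the Hochschild complex of the category $\cH$ with coefficients in the functor $X\otimes-$. The algebra $E=\HH(\cH)$ acts on it through the right action of $\cH$ on itself.

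\begin{theorem}[\cite{GHW}; in degree zero \cite{EL}]\label{ghw}
We have $H^*(E)=\CC W\ltimes(R\otimes\wedge\h^*)$. The subalgebra $R\otimes\wedge\h^*$ is the cohomology of $\HH(\cH_\varnothing)=\HH(R)$. The element $w$ is the class of the identity of $F_b$, for any lift $b$ of $w$.
\end{theorem}

For $x\in\h^*$ we denote by $\theta_x$ the corresponding generator of $\wedge\h^*$. It has weight $1$ and degree $-1$, and it is the image of $x$ under the Connes operator of $\HH(R)$. We put $E_1=H^{-1}(E)$.

\subsection{Torus actions}\label{tori}
Let a compact torus $T$ act on $K\in\cV$. We write $H_T(K)$ for the cohomology of the homotopy invariants $K^{hT}$. If $T$ is a circle, then $H^*(BT)=\CC[\epsilon]$, with $\epsilon$ of weight $0$ and degree $2$, and $K$ is the cone of $\epsilon$ on $K^{hT}$. The Bockstein operator $D$ on $H^*(K)$ has degree $-1$ and is the action of the fundamental class of $T$.

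Suppose in addition that $H^*(K)$ is finite dimensional in each weight. Then the Bockstein spectral sequence starts from $H^*(K)$, has differentials of degrees $-1,-3,\dots$, and converges to $(H_T(K)/\epsilon\text{-torsion})/\epsilon$.

\begin{lemma}\label{fixed}
Let $T$ act on a space $B\Gamma$, with $\Gamma$ discrete, and suppose that the orbit map $\pi_1(T)\to\Gamma$ is trivial. Then $(B\Gamma)^{hT}\to B\Gamma$ is an equivalence.
\end{lemma}

\begin{proof}
The identity component of the space of self-equivalences of $B\Gamma$ is $BZ(\Gamma)$. So the action is classified by the orbit map $\pi_1(T)\to Z(\Gamma)$, and is trivial. Since $BT$ is simply connected, $\Map(BT,B\Gamma)=B\Gamma$.
\end{proof}

\section{The torus action on the trace}

\subsection{Conjugation by Rouquier complexes}

\begin{lemma}\label{conj}
Let $b\in\Br$ have image $w$, and suppose that conjugation by $b$ permutes the $\sigma_s$, $s\in J$. Then $X\mapsto F_bXF_b^{-1}$ preserves $\cS_J$. On $\cH_J$ it is canonically isomorphic, as a monoidal functor, to the twist of bimodules by $w$.
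\end{lemma}

\begin{proof}
The object $B_s$ is the fiber of a nonzero morphism $\one\to F_s$, and by (\ref{hom1F}) this morphism is unique up to a scalar. So $b\sigma_sb^{-1}=\sigma_t$ implies $F_bB_sF_b^{-1}\cong B_t$. This proves the first claim.

The functor $\rho$ embeds $\cS_J$ fully into the abelian category of bimodules. So for $X\in\cS_J$ the isomorphism $\rho(F_bXF_b^{-1})\cong R_wXR_{w^{-1}}$ lifts uniquely, and the lifts are natural and monoidal. There are no higher coherences to check, since $\cS_J$ is an ordinary category.
\end{proof}

\subsection{The full twist}
The group $\ZZ$ is commutative, so $\cV[\ZZ]$ is an algebra in monoidal categories. It acts on $\cV[\Br]$ through the central element $\pi$.

\begin{proposition}\label{central}
The category $\cH$ is a module over $\cV[\ZZ]$ in monoidal categories, and Rouquier's functor $\cV[\Br]\to\cH$ is a morphism of modules.
\end{proposition}

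\begin{proof}
Let $\mathcal Z$ be the Drinfeld center of $\cH$. A module structure is the same as an $\mathbb E_2$-monoidal functor $\ZZ\to\mathcal Z$, see \cite[Section 5.3.1]{Lu}. Put $\Pi=F_\pi$.

The category $\mathcal Z$ is the totalization of the categories of functors $\cS^{\otimes k}\to\cH$. For a central object with underlying object $\Pi^j$, all these functors take values in $\Pi^j\cS$. This subcategory has its Hom complexes in degree zero. Hence such central objects form an ordinary category, namely that of half-braidings of $\Pi^j$ with $\cS$ in the classical sense.

Lemma \ref{conj} gives a half-braiding $\gamma$ for $\Pi$. The powers of $(\Pi,\gamma)$ span an ordinary braided groupoid $\mathcal Z_0\subset\mathcal Z$, with group of isomorphism classes $\ZZ$ and automorphism groups $\CC^\times$.

We now compute $\gamma$ on Rouquier complexes. We have $\rho(\Pi)=R\la2N\ra[2N]$, so $\rho(\gamma)$ may be viewed as an automorphism of the functor $\rho$. By construction it is the identity on objects of $\cS$. There are no negative Ext groups between bimodules, so it is the identity automorphism of $\rho|_\cS$, and hence of $\rho$. The shift $[2N]$ is even and contributes no signs. Therefore
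\begin{equation}\label{gam}
\gamma_{F_b}\ \text{ is Rouquier's isomorphism }\ \Pi F_b\cong F_{\pi b}=F_{b\pi}\cong F_b\Pi.
\end{equation}

For $b=\pi$ this says that the self-braiding of $\Pi$ is the identity. A braided groupoid such as $\mathcal Z_0$ is classified by the self-braiding of its generator \cite{JS}. So there is a braided functor $\ZZ\to\mathcal Z_0$ with $1\mapsto(\Pi,\gamma)$. This gives the module structure.

The action of $\ZZ$ preserves the monoidal groupoid of Rouquier complexes, which is an ordinary groupoid. The isomorphisms $\Pi^jF_b\cong F_{\pi^jb}$ are associative, and by (\ref{gam}) they are monoidal in the pair $(j,b)$. For ordinary groupoids this is all that a morphism of modules requires.
\end{proof}

\subsection{Equivariant objects}\label{eqobj}
Apply $\Tr$ to Proposition \ref{central}. We find that the group $LB\ZZ=LS^1$ acts on $\cT$ and on $LB\Br$, compatibly with rotation. The subgroup $S^1$ of constant loops is fixed by rotation. Thus $\TT=S^1\times S^1$ acts on both, and the map
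\begin{equation}\label{loops}
LB\Br\to\cT,\qquad b\mapsto\tr F_b,
\end{equation}
is $\TT$-equivariant. We orient the two circles so that their orbits through $b\in LB\Br$ are the automorphisms $b$ and $\pi^{-1}$.

By construction, the orbit of the second circle through $\tr X$ is conjugation by $\pi^{-1}$. Explicitly, it is the composite $\tr X\cong\tr(\Pi^{-1}X\Pi)\cong\tr X$ of the cyclicity of $\tr$ and the isomorphism of Lemma \ref{conj}. This holds naturally in $X\in\cH$.

\begin{proposition}\label{equiv}
(i) The object $\tr\one$ has a unique $\TT$-equivariant structure.

(ii) If $\beta$ is periodic of slope $c$, then $\tr F_\beta$ has a canonical $\TT_c$-equivariant structure. The centralizer of $\beta$ acts on it by equivariant automorphisms.
\end{proposition}

\begin{proof}
(i) By Theorem \ref{ghw}, the weight zero part of $H^*(E)$ is $\CC W$, in degree zero. So the component of $\tr\one$ in the space of objects of $\cT$ is $B\Gamma$, for the discrete group $\Gamma=(\CC W)^\times$. By (\ref{loops}), the orbits of the two circles are the images of $1$ and $\pi^{-1}$ in $W$. Both are trivial, and Lemma \ref{fixed} applies.

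(ii) The component of $\beta$ in $LB\Br$ is the classifying space of its centralizer. The orbit of $\TT_c$ is $\beta^{n_0}\pi^{-m_0}=1$. Apply Lemma \ref{fixed} and then the map (\ref{loops}).
\end{proof}

\section{Annular homology}

\subsection{The algebra $A$}
We regard $E_0$ as a left $E$-module. Choose a basis $x_j$ of $\h^*$, with dual basis $y_j$, and write $\theta_j=\theta_{x_j}$. Then $E_1=\bigoplus_jE_0\theta_j$. The truncation $E'=\tau^{\ge-1}E$ fits into a triangle of left $E$-modules
\begin{equation}\label{post}
E_1[1]\xrightarrow{\ i\ }E'\xrightarrow{\ p\ }E_0\xrightarrow{\ \mathbf y\ }E_1[2].
\end{equation}

\begin{lemma}\label{algA}
There is an isomorphism of bigraded algebras $\Ext_E(E_0,E_0)\cong A$. Here $x\in\h^*$ and $w\in W$ are the right multiplications by $x$ and $w^{-1}$, and the $y_j$ are the components of $\mathbf y$.
\end{lemma}

\begin{proof}
Use the multiplicative spectral sequence starting from $\Ext_{H^*(E)}(E_0,E_0)$. By Theorem \ref{ghw} and Koszul duality for $\wedge\h^*$, this algebra is $A$. The part of degree $k$ in the $y_j$ is $\Ext^k$ and lies in total degree $2k$. So there are no differentials, and each total degree has a single filtration step. The $y_j$ are the components of the extension class of $H^*(E')$, so they detect $\mathbf y$.
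\end{proof}

For $Y\in\cT$, put $C(Y)=\Hom(\tr\one,Y)\otimes_EE_0$ and $\AH(Y)=H^*C(Y)$. The latter is a bigraded $A$-module, and $\AH(\beta)=\AH(\tr F_\beta)$.

\subsection{Finiteness and support}

\begin{proposition}\label{fin}
Let $X$ be a bounded complex of Soergel bimodules.

(i) The complex of $R$-modules $C(\tr X)$ has a finite filtration with quotients $\Hom(\Delta_v,X\nabla_v)$, $v\in W$. It has another one whose quotients are the $R$-duals of $\Hom(X\Delta_v,\nabla_v)$.

(ii) The $R$-module $\AH(\tr X)$ is finitely generated. Its graded Euler characteristic is $(1-q)^{-\dim\h}$ times the trace of $X$ on the regular representation of the Hecke algebra.

(iii) If $\beta$ has image $w$, then $\AH(\beta)$ is supported on $W\cdot\h^w$.
\end{proposition}

\begin{proof}
By Theorem \ref{ghw}, $E$ is a free right $\HH(R)$-module with basis $W$. So $E_0=E\otimes_{\HH(R)}R$. By (\ref{homtr}) and base change for Hochschild homology,
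$$
C(\tr X)=\HH(\cH;X\otimes-)\otimes_{\HH(R)}R=\HH(\cH/R;X\otimes-),
$$
the Hochschild complex relative to $R$. Given a full exceptional collection, the Hochschild complex of a functor is filtered by the diagonal entries of its matrix. Taking the collections $(\nabla_v)$ and $(\Delta_v)$ gives (i). Part (ii) follows.

For (iii), consider the left and right actions of $R$ on $F_\beta$. They induce the same action on $\AH(\beta)$, by cyclicity of the Hochschild complex. On the other hand, they differ by $w$ in $\End(F_\beta)=R$. So this action factors through $\CC[\h^w]$. On $R^W$ it agrees with the $R$-linear structure, because $R^W$ acts in the same way on the two sides of a Soergel bimodule. Thus the invariants vanishing on $\h^w$ annihilate $\AH(\beta)$.
\end{proof}

\subsection{Rank one}

\begin{lemma}\label{rank1}
Let $W=\{1,s\}$ and $\dim\h=1$. Then $\AH(\sigma_s^{\pm1})$ is one-dimensional, and $s$ acts on it by $\pm1$.
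\end{lemma}

\begin{proof}
Use the first filtration of Proposition \ref{fin}(i) for $F_s$ and the second for $F_s^{-1}$. The terms with $v=s$ vanish, since $\Hom(\Delta_s,\nabla_1)=\Hom(\Delta_1,\nabla_s)=0$. The terms with $v=1$ are $\Hom(\one,F_s)=\CC$ and its dual. So both spaces are one-dimensional, and $\AH(\sigma_s)$ lies in degree zero.

The complex $C(\tr B_s)$ lies in nonpositive degrees. Hence $\AH(\sigma_s)$ is the cokernel of $H^0C(\tr B_s)\to E_0$. Multiplication in the first factor, $B_s\otimes_RB_s\to B_s$, is a split surjection. So the image contains the class of the identity of $B_s$, which is $1-s$. Therefore $s$ acts trivially on $\AH(\sigma_s)$.

Finally, $F_s-qF_s^{-1}=1-q$ in the Hecke algebra, and $\AH(\tr\one)=E_0$. Taking graded Euler characteristics shows that $\AH(\sigma_s)$ and $\AH(\sigma_s^{-1})$ together contain both characters of $W$.
\end{proof}

\section{The equivariant Ext algebra}

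\subsection{A flat deformation}\label{flat}
By Proposition \ref{equiv}(i), $\TT$ acts on the dg algebra $E$. Truncation is functorial, so (\ref{post}) is a triangle of equivariant modules. A module concentrated in one degree has a unique equivariant structure, so the decomposition $E_1=\bigoplus E_0\theta_j$ is equivariant too. Put
$$
\mathbf A=\Ext_{E,\TT}(E_0,E_0):=H_\TT(\End_E(E_0)).
$$
This is an algebra over $H^*(B\TT)=\CC[\epsilon_1,\epsilon_2]$.

The algebra $A$ lies in nonnegative even degrees. Hence $\mathbf A$ is free over $\CC[\epsilon_1,\epsilon_2]$, with $\mathbf A/(\epsilon_1,\epsilon_2)=A$. The ideal $(\epsilon_1,\epsilon_2)$ is zero in degree $0$ and in bidegrees $(-1,2)$ and $(-2,4)$. So $W$, $\h^*$ and $\h$ lift uniquely to $\mathbf A$. The lifts satisfy all the defining relations of $A$, except that
$$
[y,x]\in\epsilon_1\CC W+\epsilon_2\CC W.
$$
It remains to compute this commutator, which we may do one circle at a time.

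\subsection{The commutator}
Let $T\subset\TT$ be a circle with parameter $\epsilon$, and let $D$ be the corresponding operator on $H^*(E)$. It preserves weights. So for $x\in\h^*$ we can write $Dx=\sum_ja_j(x)\theta_j$ with $a_j(x)\in\CC W$.

\begin{lemma}\label{comm}
In $\Ext_{E,T}(E_0,E_0)$, the commutator $[y_j,x]$ equals $\pm\epsilon$ times the right multiplication by $a_j(x)$. The sign depends only on sign conventions.
\end{lemma}

\begin{proof}
Equivariant $E$-modules form a $\CC[\epsilon]$-linear dg category. Its Hom complexes reduce modulo $\epsilon$ to the nonequivariant ones. Choose cocycles $x_{(0)}$ and $x_{(1)}$ in it which represent right multiplication by $x$ on $E_0$ and on $E_1$. Since $x$ commutes with the $\theta_j$, the components of the class of $\mathbf yx_{(0)}-x_{(1)}\mathbf y$ are the $[y_j,x]$. This class is divisible by $\epsilon$. So
$$
\mathbf yx_{(0)}-x_{(1)}\mathbf y=\epsilon a+dk
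$$
for a cocycle $a:E_0\to E_1$ of degree zero and a cochain $k$.

Write $E'$ as the fiber of $\mathbf y$. Let $\tilde x$ be its triangular endomorphism with entries $x_{(0)}$, $x_{(1)}$ and $\pm k$. Then $d\tilde x=\pm\epsilon\,iap$. Thus $\tilde x$ is closed modulo $\epsilon$, and the Bockstein of its class is $\pm iap$.

Evaluation at $1$ identifies $H^0\End_E(E')$ with $E_0$ and $H^{-1}\End_E(E')$ with $E_1$, compatibly with $D$. It sends $\tilde x$ to $x$ and $iap$ to $a(1)$. Hence $a(1)=\pm Dx$.
\end{proof}

Replacing all $y_j$ by $-y_j$ if necessary, we assume that the sign is $+$.

\subsection{The two circles}
Let $D_1$ and $D_2$ be the operators of the two factors of $\TT$.

\begin{lemma}\label{der}
For $x\in\h^*$ we have $D_1x=\theta_x$ and
$$
D_2x=\sum_{s\in S}(x,\alpha_s^\vee)(u_0+u_1s)\theta_{\alpha_s},
$$
where the constants $u_0,u_1\in\CC$ do not depend on $(W,\h)$.
\end{lemma}

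\begin{proof}
The map $\HH(R)\to E$ is induced by the monoidal functor $\cH_\varnothing\to\cH$, so it commutes with rotation. This gives $D_1x=\theta_x$.

The second circle is not compatible with parabolic subcategories. We therefore express $D_2$ through a construction which is defined for every pure braid. Let $\mathcal Y$ be the space of objects of $\cT$ with an action of $R$, that is, of functors $\cH_\varnothing\to\cT$. Take the restriction of $\tr$ as the base point. The map forgetting the action has fiber $\Map_{\rm alg}(R,E)$ over $\tr\one$. The automorphism group of $\tr\one$ is discrete, so there is an exact sequence
\begin{equation}\label{seq}
1\to\pi_1\Map_{\rm alg}(R,E)\to\pi_1\mathcal Y\to(\CC W)^\times.
\end{equation}

The functor $\tr$ is invariant under conjugation by $\Br$. By Lemma \ref{conj}, $\Br$ acts on $\cH_\varnothing$ through $W$. Hence the pure braid group $P$ maps to $\pi_1\mathcal Y$. By Theorem \ref{ghw} its image in $(\CC W)^\times$ is trivial. Use (\ref{seq}), and restrict algebra maps to $\h^*\subset R$. We obtain a homomorphism
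$$
\delta:P\to\pi_1\Map(\h^*,E)\subset\Hom(\h^*,E_1).
$$
It has three properties.

First, $D_2|_{\h^*}=\delta(\pi^{-1})$. Indeed, $D_2x$ is the class of the orbit of $x\in E$ under the second circle. The orbit of the point $R\to E$ of $\Map_{\rm alg}(R,E)$ maps to the orbit of the base point of $\mathcal Y$. By Subsection \ref{eqobj}, the latter is conjugation by $\pi^{-1}$. Now use the injectivity in (\ref{seq}).

Second, if $b\in\Br$ has image $w$, then
$$
\delta(bgb^{-1})(wx)=w\,\delta(g)(x)\,w^{-1}\qquad(g\in P).
$$
This is because conjugation by $b$ identifies the base point of $\mathcal Y$ with its twist by $w$, and acts on the underlying object $\tr\one$ by $w$.

Third, for $s\in I$ the element $\delta(\sigma_s^2)$ comes from the trace of $\cH_{\{s\}}$, by functoriality. This category is the tensor product of the rank one Hecke category and the category of $\CC[\h^s]$-modules, and $\sigma_s$ acts on the first factor only. So $\delta(\sigma_s^2)$ kills the $s$-invariant elements of $\h^*$. It sends $\alpha_s$ to the weight one part of $E_1$ for the rank one category, which has basis $\theta_{\alpha_s}$, $s\theta_{\alpha_s}$. Thus
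$$
\delta(\sigma_s^{-2})(x)=(x,\alpha_s^\vee)(u_0+u_1s)\theta_{\alpha_s},
$$
with constants determined in rank one.

The abelianization of $P$ is free on the loops around the reflection hyperplanes, and these loops are conjugates of the $\sigma_s^2$. The full twist is a circle which links every hyperplane once, so its class is the sum of all these generators. The three properties now give the formula.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
The action and the equivariant structure were constructed in Section 3. By Lemmas \ref{comm} and \ref{der}, in $\mathbf A$ we have
\begin{equation}\label{pre}
[y,x]=\epsilon_1(x,y)+\epsilon_2\sum_{s\in S}(\alpha_s,y)(x,\alpha_s^\vee)(u_0+u_1s).
\end{equation}

We find the constants in rank one. There $\pi=\sigma_s^2$, so $\sigma_s^{\pm1}$ is periodic of slope $\pm1/2$. By Proposition \ref{equiv}(ii), the circle $\TT_{\pm1/2}$ acts on $C(\tr F_s^{\pm1})$. The equivariant cohomology of this complex is an $\mathbf A$-module on which $\epsilon_1=2\epsilon$ and $\epsilon_2=\pm\epsilon$.

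By Lemma \ref{rank1}, this module is free of rank one over $\CC[\epsilon]$, and $s$ acts on it by $\pm1$. It lies in a single weight, so $x$ and $y$ act by zero. Putting $x=\alpha_s$ and $y=\alpha_s^\vee$ in (\ref{pre}), we get
$$
4+4(u_0+u_1)=0,\qquad 4-4(u_0-u_1)=0.
$$
Hence $u_0=0$ and $u_1=-1$.

So for every $W$, relation (\ref{pre}) is the relation (\ref{rel}) with $\hbar=\epsilon_1$ and $\bc=\epsilon_2$. We obtain a homomorphism $\mathbf H\to\mathbf A$. The ordered monomials in $\h^*$, $W$ and $\h$ span $\mathbf H$ over $\CC[\hbar,\bc]$. By Subsection \ref{flat}, their images form a basis of $\mathbf A$. Thus the homomorphism is an isomorphism. $\square$

\section{Periodic braids and category $\cO$}

\subsection{Proof of Theorem \ref{main2}(i)}
By Proposition \ref{equiv}, the circle $\TT_c$ acts on $C(\tr F_\beta)$, compatibly with the action of $\End_E(E_0)$. Put
$$
\AH_c(\beta)=H_{\TT_c}\big(C(\tr F_\beta)\big),\qquad\Omega(\beta)=\AH_c(\beta)/(\hbar-1).
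$$
By Theorem \ref{main1}, $\AH_c(\beta)$ is a bigraded $\mathbf H$-module on which $\hbar=n_0\epsilon$ and $\bc=m_0\epsilon$. The centralizer of $\beta$ acts on it by module automorphisms. Thus $\Omega(\beta)$ is an $H_c$-module, graded by weight and by the parity of the degree.

The quotient $\AH_c(\beta)/\epsilon$ embeds into $\AH(\beta)$, which is finitely generated over $R$ by Proposition \ref{fin}(ii). The degrees in $\AH_c(\beta)$ are bounded below, so it is finitely generated over $R[\epsilon]$. Therefore $\Omega(\beta)$ is finitely generated over $R$. Its weights are bounded below, so $\h$ acts locally nilpotently. Hence $\Omega(\beta)\in\cO_c$.

Let $\Omega_j$ be the image of the degree $j$ part of $\AH_c(\beta)$. It is a $\CC W\ltimes R$-submodule, with $\Omega_j\subset\Omega_{j+2}$ and $\h\Omega_j\subset\Omega_{j+2}$. By finite generation, these submodules form finite filtrations of the even and odd parts. We have
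$$
\gr\Omega(\beta):=\bigoplus_j\Omega_j/\Omega_{j-2}=(\AH_c(\beta)/\epsilon\text{-torsion})/\epsilon.
$$
So the required spectral sequence is the Bockstein spectral sequence of Subsection \ref{tori}. $\square$

\subsection{Proof of Theorem \ref{main2}(ii)}
The module $\gr\Omega(\beta)$ is a subquotient of $\AH(\beta)$ with the same Euler characteristic. The statement about the support follows from Proposition \ref{fin}(iii).

The full twist acts on the Hecke module attached to $\tau$ by $q^{N-\kappa(\tau)}$. So the eigenvalues of $\beta$ on this module are $q^{c(N-\kappa(\tau))}$ times roots of unity, and the roots of unity can be read off at $q=1$. This gives the known formula (see \cite{BM})
$$
\chi^q_\tau(\beta)=\chi_\tau(w)\,q^{c(N-\kappa(\tau))}.
$$
Proposition \ref{fin}(ii) now gives the superdimension.

If $c\ne0$, the sum over $\tau$ has constant term $1$, because $\kappa(\tau)=N$ only for the trivial representation. If $c=0$, then $\beta=1$ and the sum is $|W|$. So $\Omega(\beta)\ne0$. $\square$

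\subsection{Proof of Theorem \ref{main2}(iii)}
The braid $\beta=(\sigma_1\cdots\sigma_r)^m$ is periodic of slope $c=m/h$ and has length $rm$. Its image has no nonzero fixed vectors, so $\AH(\beta)$ is finite dimensional. We bound its weights.

We have $F_sB_s\cong B_s\la1\ra[1]$. So $F_s^2$ is an iterated extension of $F_s$, $F_s\la1\ra[1]$ and $\one\la1\ra[2]$. If $sv>v$, then $F_s\Delta_v=\Delta_{sv}$. If $sv<v$, it follows that $F_s\Delta_v$ is an iterated extension of $\Delta_v$, $\Delta_v\la1\ra[1]$ and $\Delta_{sv}\la1\ra[2]$.

By induction, $F_\beta\Delta_v$ is built from objects $\Delta_{v'}$ with weight shifts between $0$ and $rm$. Exactly one of them has shift $0$, and its label is the Demazure product of $\beta$ and $v$. Since $\beta$ contains every generator, this label equals $v$ only for the longest element $v$.

The second filtration of Proposition \ref{fin}(i) now shows that $C(\tr F_\beta)$ is built from free $R$-modules generated in weights $0,\dots,rm$, with exactly one generator of weight $0$. Hence $\AH(\beta)$ has no negative weights, and its weight $0$ part is one-dimensional. Let $t$ be its top weight. The Koszul complex shows that $C(\tr F_\beta)\otimes_R\CC$ has nonzero cohomology in weight $t+r$. So $t\le r(m-1)$.

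The only finite dimensional irreducible $H_{m/h}$-module is $L_{m/h}(\CC)$, and its top and bottom weights differ by $r(m-1)$; see \cite{BEG} and \cite[Section 5.2]{R2}. So every graded composition factor of $\Omega(\beta)$ is a copy of this module that starts in weight $0$. There is at most one such factor, and by (ii) there is at least one. $\square$

\section{Colored torus knots and modules with minimal support}

In this section $W=S_n$, $\h=\CC^n$, $n=dn_0$, $m=dm_0>0$ and $\beta=(\sigma_1\cdots\sigma_{n-1})^m$. We write $\cH_n$ and $\cT_n$ to indicate the number of strands. For a partition $\mu$, let $V_\mu$ be the irreducible representation of the symmetric group, and $e_\mu$ a corresponding primitive idempotent.

\subsection{Known results in type A}
Triply graded homology $\HHH^k(\beta)$ is the cohomology of the complex obtained by applying Hochschild cohomology $\HH^k(R,-)$ to the terms of $F_\beta$, see \cite{Kh}. We use the following four results.\begin{theorem}\label{known}
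(i) (Annular evaluation, \cite{QRS,GW,GHW}.) For $X\in\cS$, the object $\tr X$ is a direct sum of weight shifts of the objects $e_\mu\tr\one$, with graded multiplicities $\chi^q_\mu(X)$. There are isomorphisms
$$
\HH^k(R,X)\cong\Hom_{S_n}(\wedge^k\CC^n,\AH(\tr X))\la-k\ra,
$$
natural in $X$.

(ii) (\cite{HM}.) The homology $\HHH(\beta)$ of a positive torus link lies in even homological degrees.

(iii) (\cite[Theorem 1.4]{EGL}.) Define integers $c^\mu_{\lambda,n_0}$ by the identity of Schur functions $s_\lambda(x_1^{n_0},x_2^{n_0},\dots)=\sum_\mu c^\mu_{\lambda,n_0}s_\mu$. Then $L_c(n_0\lambda)$, graded by the Euler element, has graded $S_n$-character
$$
\sum_\mu c^\mu_{\lambda,n_0}\,q^{\frac n2-c\kappa(\mu)}\,[R\otimes V_\mu].
$$

(iv) (\cite{BE}.) For $c>0$, every nonzero $H_c$-module has a nonzero $S_n$-invariant vector.
\end{theorem}

In (iii) we have tensored the formula of \cite{EGL} with a polynomial ring in one variable, since our $\h$ is $\CC^n$.

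We have $\AH(e_\mu\tr\one)=R\otimes V_\mu$. So by (i), $\AH(\tr X)$ lies in degree zero for $X\in\cS$, and $\AH(\beta)$ can be computed term by term. Therefore
\begin{equation}\label{hhh}
\HHH^k(\beta)\cong\Hom_{S_n}(\wedge^k\CC^n,\AH(\beta))\la-k\ra.
\end{equation}
Likewise, for any bounded complex $X$, the graded equivariant Euler characteristic of its annular homology is
\begin{equation}\label{euler}
[\AH(\tr X)]=\sum_\mu\chi^q_\mu(X)\,[R\otimes V_\mu].
\end{equation}

\subsection{Cabling}\label{cabling}
Divide the strands into $n_0$ consecutive blocks of size $d$, and let $J$ consist of the simple reflections within the blocks. Then $\cH_J=\cH_d^{\otimes n_0}$. For $d\nmid i$ we have $\beta\sigma_i\beta^{-1}=\sigma_{i+m}$, with indices modulo $n$. By Lemma \ref{conj}, conjugation by $F_\beta$ acts on $\cH_d^{\otimes n_0}$ by moving the factors $m_0$ steps. This permutation $\phi$ is a single cycle.

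Thus $X\mapsto\tr(XF_\beta)$ induces a functor from the $\phi$-twisted trace of $\cH_d^{\otimes n_0}$ to $\cT_n$. Contracting the factors one at a time identifies this twisted trace with $\cT_d$. We obtain a functor
$$
\cab:\cT_d\to\cT_n,\qquad\cab(\tr X)=\tr(XF_\beta),
$$
where $X\in\cH_d$ is placed on the first block. By Theorem \ref{ghw}, $S_d$ acts on $\tr\one\in\cT_d$. So it acts on $\cab(\tr\one)=\tr F_\beta$, and by (\ref{hhh}) on $\HHH(\beta)$.

\begin{definition}
$\HHH_\lambda(T(m_0,n_0))=e_\lambda\HHH(\beta)$.
\end{definition}

\begin{lemma}\label{lift}
Up to a nonzero scalar, the transposition $(i,i+1)\in S_d$ acts on $\tr F_\beta$ as conjugation by $\prod_{j=0}^{n_0-1}\sigma_{i+jd}$. This braid commutes with $\beta$.
\end{lemma}

\begin{proof}
The transposition acts on $\tr\one\in\cT_d$ as conjugation by $F_{\sigma_i}$. In the twisted trace this becomes conjugation by the $\phi$-invariant object $F_{\sigma_i}\boxtimes\cdots\boxtimes F_{\sigma_i}$. The image of this object in $\cH_n$ is $F_g$, where $g$ is the stated product. So the transposition acts on $\tr F_\beta$ through an isomorphism $F_gF_\beta\cong F_\beta F_g$. Any two such isomorphisms differ by a scalar.
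\end{proof}

\begin{lemma}\label{char}
For every partition $\lambda$ of $d$,
$$
[e_\lambda\AH(\beta)]=\sum_\mu c^\mu_{\lambda,n_0}\,q^{c(N-\kappa(\mu))}\,[R\otimes V_\mu].
$$
\end{lemma}

\begin{proof}
Let $X$ be a Soergel bimodule on $d$ strands. Apply $\cab$ to the decomposition of $\tr X$ in Theorem \ref{known}(i), and use (\ref{euler}). We get
$$
\sum_\lambda\chi^q_\lambda(X)\,[e_\lambda\AH(\beta)]=\sum_\mu\chi^q_\mu(X\beta)\,[R\otimes V_\mu].
$$
The $\chi^q_\lambda$ are linearly independent. So it suffices to know that
$$
\chi^q_\mu(X\beta)=q^{c(N-\kappa(\mu))}\sum_\lambda c^\mu_{\lambda,n_0}\,\chi^q_\lambda(X).
$$

This is the formula of Rosso and Jones \cite{RJ}; we recall the argument to fix the normalization. Restrict the Hecke module attached to $\mu$ to the parabolic subalgebra of $S_d^{n_0}$. The braid $\beta$ permutes the isotypic components, and only those of type $(\lambda,\dots,\lambda)$ contribute to the trace. On such a component $\beta$ is the cyclic permutation of the factors, tensored with an operator $b_\lambda$ on the multiplicity space. The contribution is $\chi^q_\lambda(X)$ times the trace of $b_\lambda$.

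Since $b_\lambda^{n_0}=q^{m_0(N-\kappa(\mu))}$, the trace of $b_\lambda$ is $q^{c(N-\kappa(\mu))}$ times its value at $q=1$. That value is the trace of an $n_0$-cycle on $\Hom_{S_d^{n_0}}(V_\lambda^{\otimes n_0},V_\mu)$, which is $c^\mu_{\lambda,n_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
The group algebra of the centralizer of $\beta$ acts on $\AH_c(\beta)\oplus\AH(\beta)$; let $\mathcal E$ be its image. It consists of bidegree preserving endomorphisms of a finitely generated $R[\epsilon]$-module, so it is finite dimensional. By Lemma \ref{lift}, the image of $\mathcal E$ in $\End\AH(\beta)$ contains $e_\lambda$. Idempotents lift along surjections of finite dimensional algebras, so we may choose an idempotent lift $\tilde e_\lambda\in\mathcal E$.

The module $\Omega_\lambda=\tilde e_\lambda\Omega(\beta)$ is a filtered direct summand of $\Omega(\beta)$. The idempotent acts on the Bockstein spectral sequence, and cuts out a spectral sequence from $e_\lambda\AH(\beta)$ to $\gr\Omega_\lambda$.

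Apply $\Hom_{S_n}(\wedge^k\CC^n,-)$ to it. By (\ref{hhh}) and Theorem \ref{known}(ii), the first page lies in even degrees. All the differentials have odd degree, so they vanish. Hence
\begin{equation}\label{final}
\HHH^k_\lambda(T(m_0,n_0))\cong\Hom_{S_n}(\wedge^k\CC^n,\gr\Omega_\lambda)\la-k\ra.
\end{equation}

It remains to identify $\Omega_\lambda$. The case $k=0$ of (\ref{final}) shows that its odd part has no $S_n$-invariants. By Theorem \ref{known}(iv), the odd part is zero. So the graded character of $\Omega_\lambda$ is the Euler characteristic computed in Lemma \ref{char}. By Theorem \ref{known}(iii), this is the character of $L_c(n_0\lambda)$ multiplied by $q^{cN-n/2}$.

The graded composition factors of $\Omega_\lambda$ are modules $L_c(\mu)$ with shifted gradings. The graded characters of all such modules are linearly independent, as one sees from their lowest weight spaces. Therefore $\Omega_\lambda\cong L_c(n_0\lambda)$.

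Let $F_j$ be the image in $\Omega_\lambda$ of the degree $2j$ part of $\tilde e_\lambda\AH_c(\beta)$. Then (\ref{final}) is the required isomorphism. Under it, the weight on $\HHH^k_\lambda$ is the eigenvalue of the Euler element plus $cN-\frac n2-k$. $\square$

\begin{example}
Let $n=2$, and discard the trivial summand of $\h$, so that $R=\CC[x]$.

For the trefoil, $\AH(\sigma^3)$ has three basis vectors, of bidegrees $(0,0)$, $(1,-2)$ and $(2,-2)$. The middle one spans the sign representation. The module $\Omega(\sigma^3)$ is $L_{3/2}(\CC)=\CC[x]/(x^3)$, with $F_{-2}=0$, $F_{-1}=(x)$, and $F_0$ the whole module.

For the Hopf link, $\Omega(\sigma^2)=L_1((2))\oplus L_1((1,1))$, and both summands are free of rank one over $\CC[x]$. On the second the filtration has one step. On the first it is $x\CC[x]\subset\CC[x]$, and the quotient accounts for the $x$-torsion class in the homology of the Hopf link.
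\end{example}

\end{document}
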